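\documentclass[11pt]{amsart}
\usepackage{amssymb,fullpage}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}\newcommand{\E}{\mathbb E}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}\newcommand{\cY}{\mathcal Y}
\newcommand{\cH}{\mathcal H}\newcommand{\cL}{\mathcal L}\newcommand{\cJ}{\mathcal J}
\newcommand{\fH}{\mathfrak H}\newcommand{\Mb}{\overline M}
\newcommand{\hO}{\widehat\Omega}\newcommand{\hT}{\widehat\Theta}
\newcommand{\db}{\bar\partial}
\DeclareMathOperator{\vol}{vol}\DeclareMathOperator{\covol}{covol}
\DeclareMathOperator{\Av}{Av}\DeclareMathOperator{\Th}{Th}
\DeclareMathOperator{\Ob}{Ob}\DeclareMathOperator{\age}{age}
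\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Aut}{Aut}
\renewcommand{\Re}{\operatorname{Re}}\renewcommand{\Im}{\operatorname{Im}}

\title{Gromov--Witten invariants of toroidal orbifolds: T-duality and modularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove T-duality for the Gromov--Witten theory of the quotient $[A/G]$ of an abelian variety by a finite group, in all genera, for all insertions, and in the cohomology of $\Mb_{g,n}$. To this end we identify an explicit non-holomorphic completion of the Gromov--Witten classes with a theta form on the space of admissible covers. We draw two consequences. If $G$ fixes the origin, the completed theories of $[A/G]$ and of the dual orbifold $[\hat A/G]$ are isomorphic after inversion of the K\"ahler class. For any action, the completed theory is modular in all K\"ahler parameters at once, for a subgroup of finite index in the T-duality group. In particular the potentials of the Calabi--Yau threefold $[E^3/\Z_3]$ are Hermitian quasi-modular forms of degree three.
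\end{abstract}

\maketitle

\section{Introduction}

A string moving on a flat torus does not distinguish the torus from its dual, provided the complexified K\"ahler class is inverted. This symmetry, known as T-duality, persists for toroidal orbifolds, where it mixes the twisted sectors by a finite Fourier transform \cite{DVV,LMN}. It belongs to an arithmetic group acting on the K\"ahler moduli space; for the $\Z_3$ orbifold of a six-torus this is an integral form of $SU(3,3)$ \cite{FFS}. Combined with the holomorphic anomaly of the topological string \cite{BCOV,ABK}, T-duality makes two predictions. Dual orbifolds should have equivalent Gromov--Witten theories, and the Gromov--Witten potentials should be holomorphic parts of modular forms for the duality group. The second prediction is the toroidal case of the Modularity Conjecture discussed in \cite{MR,IMRS}.

Modularity is known in dimension one. For elliptic curves it is due to Okounkov and Pandharipande \cite{OP} and, at the level of cycles, to Oberdieck and Pixton \cite{OPi}. For elliptic orbifold lines it is due to Milanov, Ruan, Krawitz, Shen and Zhou \cite{MR,KS,MRS,SZ}. In higher dimension, Iritani, Milanov, Ruan and Shen treat certain quotients of Fermat hypersurfaces \cite{IMRS}. Their method needs semisimple quantum cohomology, and so does not reach Gorenstein Calabi--Yau threefolds. Oberdieck has recently made related conjectures for families of abelian varieties \cite{Ob}.

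Here we prove both predictions in every dimension. Let $X=[A/G]$, with $A$ an abelian variety and $G$ a finite group. Its Gromov--Witten classes form series $\Omega_{g,n}(t)$ with values in $H^*(\Mb_{g,n},\C)$. The K\"ahler parameter $t$ is a matrix in a tube domain $\fH$, and we show that the series converge on all of $\fH$. Equation~\eqref{eq:completion} defines a completion $\hO_{g,n}(t)$. It is a polynomial in the entries of $(\Im t)^{-1}$ with holomorphic coefficients and constant term $\Omega_{g,n}(t)$, and it satisfies the holomorphic anomaly equation~\eqref{eq:hae}.

\begin{thm}[T-duality]\label{thm:T}
Suppose that $G$ fixes the origin of $A$, and let $\hat X=[\hat A/G]$ be the quotient of the dual abelian variety. For all $t\in\fH$ and all Chen--Ruan classes $\alpha_i$ of $\hat X$,
\[
\hO^{\hat X}_{g,n}(-t^{-1};\alpha_1,\dots,\alpha_n)=(\vol A\,\det t)^{2g-2}\;\hO^X_{g,n}(t;\mathsf S_t\alpha_1,\dots,\mathsf S_t\alpha_n),
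\]
where $\mathsf S_t$ is the isomorphism \eqref{eq:S}.
\end{thm}

The two orbifolds need not be isomorphic. For instance, if $E$ is an elliptic curve, the theorem relates the Weyl group quotients of $E\otimes(\text{cocharacter lattice})$ for two Langlands dual groups.

\begin{thm}[Modularity]\label{thm:mod}
For any action of $G$ on $A$, the T-duality group $\Gamma_X$ has a subgroup $\Gamma$ of finite index, independent of $g$ and $n$, such that for $\gamma=(\gamma_{jl})\in\Gamma$
\[
\hO_{g,n}(\gamma t;\alpha_1,\dots,\alpha_n)=\det(\gamma_{21}t+\gamma_{22})^{2g-2}\;\hO_{g,n}(t;\mathsf J\alpha_1,\dots,\mathsf J\alpha_n),
\]
where $\mathsf J=\mathsf J(\gamma,t)$ is the automorphy factor \eqref{eq:J}.
\end{thm}

We call a holomorphic function \emph{quasi-modular} if it is the constant term of a polynomial in $(\Im t)^{-1}$, with holomorphic coefficients, which transforms as a modular form.

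\begin{cor}\label{cor:Z}
For the Calabi--Yau threefold $[E^3/\Z_3]$, every genus $g$ correlator of $n$ twisted classes is a Hermitian quasi-modular form of degree $3$ and weight $2g-2+n$ in the nine untwisted K\"ahler parameters. For the $\Z_7$ orbifold it is a Hilbert quasi-modular form for $\Q(\cos\frac{2\pi}7)$ of parallel weight $2g-2+n$.
\end{cor}

Both theorems rest on Theorem~\ref{thm:comp}, which represents $\hO$ by a differential form on the space of smooth $G$-covers. The form is a sum of Mathai--Quillen forms \cite{MQ} over homotopy classes of maps. It is a version with marked points of the theta form of Kudla and Millson \cite{KM}; the link between these two constructions is explained in \cite{Br}. Such forms have been studied at the boundary of locally symmetric spaces by Funke and Millson \cite{FM}, and along one-parameter degenerations by Garc\'ia \cite{Ga}. We use the same basic tool, partial Poisson summation, along all strata at once. Deriving duality from Poisson summation over winding sectors is the classical argument of the physics literature \cite{DVV}. Completing a Gromov--Witten theory by a non-holomorphic element of Givental's group is an idea taken from \cite{MR,MRS}.

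\subsection{Plan of the paper}
Section~\ref{sec:A} defines the completion and presents the virtual class as an Euler class. Section~\ref{sec:theta} constructs the theta form and identifies its class. In Section~\ref{sec:warm} we test the formulas against known series in dimension one. Section~\ref{sec:main} proves the results stated above. The estimates near the boundary are gathered in the Appendix.

\section{The $A$-model side}\label{sec:A}

\subsection{The orbifolds $[A/G]$}

\subsubsection{The geometric set-up}
Write $A=U/\Lambda$. The group $G$ may act by translations as well, and we let it act on $U$ through its linear part. Fix an invariant Hermitian metric on $U$. Vectors are columns in an orthonormal basis, ${}^*$ is the adjoint, and $\vol$ is the Riemannian volume. For $t\in\End(U)^G$ write $t=B+iY$ with $B,Y$ Hermitian, and put
\[
\fH=\{t\in\End(U)^G: Y>0\},\qquad \omega_t=\tfrac i2\sum t_{lj}\,du^j\wedge d\bar u^l .
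\]
The Chen--Ruan cohomology of $X$ and its pairing are
\[
\cH=\Big(\bigoplus_{h\in G}H^*(A^h,\C)\Big)^G,\qquad \eta(\alpha,\alpha')=\frac1{|G|}\sum_h\int_{A^h}\alpha_h\wedge\alpha'_{h^{-1}} .
\]
The components of $A^h$ are tori with tangent space $U^h$. We identify classes with translation invariant forms. In orthonormal coordinates on $U^h$, define
\begin{equation}\label{eq:lambda}
\lambda=-\frac i{2\pi}\sum (Y^{-1})_{jl}\;\iota\Big(\frac\partial{\partial\bar u^l}\Big)\,\iota\Big(\frac\partial{\partial u^j}\Big).
\end{equation}
Thus $4\pi\lambda$ is the dual Lefschetz operator of $\omega_Y$. It is self-adjoint for $\eta$ and linear in $Y^{-1}$. The operators $\lambda$ for different $Y$ commute.

\subsubsection{The completed classes}
Throughout, $2g-2+n>0$ and $n\ge1$; for $g\geq2$ the dilaton equation recovers the case $n=0$. Let
\begin{equation}\label{eq:Omega}
\Omega_{g,n}(t;\alpha_1,\dots,\alpha_n)=\sum_\beta e^{2\pi i\langle\omega_t,\beta\rangle}\,\mathrm{st}_*\Big([\Mb_{g,n}(X,\beta)]^{\rm vir}\cap\prod \mathrm{ev}_i^*\alpha_i\Big),
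\end{equation}
where $\mathrm{st}$ is the map to $\Mb_{g,n}$ \cite{AGV}. All $\psi$-classes are those of the coarse curve.

\begin{defn}
The \emph{completed classes} are the following sums over stable graphs $\Upsilon$:
\begin{equation}\label{eq:completion}
\hO_{g,n}(t;\alpha)=\sum_\Upsilon\frac{(\mathrm{gl}_\Upsilon)_*}{|\Aut\Upsilon|}\Big(\bigotimes_{v}\Omega_{g(v),n(v)}\Big)\Big(\prod_i e^{-\psi_i\lambda}\alpha_i\;\prod_e\Big(\frac{1-e^{-(\psi_e'+\psi_e'')\lambda}}{\psi_e'+\psi_e''}\otimes1\Big)\eta^{-1}\Big).
\end{equation}
\end{defn}

In other words $\hO=e^{z\lambda}.\Omega$ for Givental's $R$-matrix action, which is a group action on cohomological field theories \cite[\S2]{PPZ}. Differentiating in $\bar t$ therefore gives
\begin{equation}\label{eq:hae}
\db\hO_{g,n}(\alpha)=\sum_{\Upsilon\text{ with one edge}}\frac{(\mathrm{gl}_\Upsilon)_*}{|\Aut\Upsilon|}\,\hO_\Upsilon\big(\alpha,(\db\lambda\otimes1)\eta^{-1}\big)-\sum_i\psi_i\,\hO_{g,n}(\dots,(\db\lambda)\alpha_i,\dots).
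\end{equation}

\subsubsection{The dualities}
The dual abelian variety is $\hat A=U/\hat\Lambda$, where $\hat\Lambda=\{\xi:\Im(u^*\xi)\in\Z\text{ for all }u\in\Lambda\}$. Note that $\vol\hat A=1/\vol A$.

Consider the $2\times2$ matrices $\gamma$ over $\End(U)^G$ which preserve the skew-Hermitian form with matrix $\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$. They form a group $\prod U(m_\rho,m_\rho)$, where the $m_\rho$ are the multiplicities of the irreducible representations in $U$. It acts on $\fH$ by $\gamma t=(\gamma_{11}t+\gamma_{12})(\gamma_{21}t+\gamma_{22})^{-1}$. The \emph{T-duality group} $\Gamma_X$ is the stabilizer of $\hat\Lambda\oplus\Lambda$ in $\prod SU(m_\rho,m_\rho)$. Put
\[
J=\gamma_{21}t+\gamma_{22},\qquad J'=\gamma_{21}t^*+\gamma_{22}.
\]
We have the standard identities
\begin{equation}\label{eq:std}
(\gamma t)^*=\gamma(t^*),\qquad (\Im\gamma t)^{-1}=JY^{-1}J^*,\qquad \det J'=\det\gamma\;\overline{\det J},
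\end{equation}
the last one in each factor $U(m_\rho,m_\rho)$ separately. Let $J^\sharp$ be the substitution $du\mapsto J\,du$, $d\bar u\mapsto \overline{J'}\,d\bar u$ in invariant forms. It is holomorphic in $t$. On the sector of $h$ we set
\begin{equation}\label{eq:J}
\mathsf J=\det\nolimits_{U/U^h}(J)\;J^\sharp .
\end{equation}

Suppose now that $G$ fixes the origin. For $\hat a\in\hat A^h$ and $a\in A^h$, lifted to $U$, the number
\[
e_h(\hat a,a)=\exp\big(2\pi i\Im((ha-a)^*\hat a)\big)
\]
depends only on the components of $\hat a$ and $a$. It is a perfect pairing of the component groups. Indeed, $\hat A^h$ is the character group of $\Lambda/(1-h)\Lambda$, whose torsion subgroup is $\pi_0(A^h)$. Write $t^\sharp$ for $J^\sharp$ when $(J,J')=(t,t^*)$. For a class $\alpha$ on $\hat A^h$ and $a\in\pi_0(A^h)$, set
\begin{equation}\label{eq:S}
(\mathsf S_t\alpha)|_a=e^{\pi i\age h}\det\nolimits_{U/U^h}(t/i)\;\vol A\;\Big(\frac{\vol\hat A^h}{|\pi_0A^h|\,\vol A^h}\Big)^{1/2}\sum_{\hat a\in\pi_0\hat A^h}e_h(\hat a,a)\;t^\sharp(\alpha|_{\hat a}).
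\end{equation}

\subsection{The obstruction theory}
Let $\cB=\Mb_{g,n}(BG)$ be the smooth proper stack of admissible $G$-covers $C\to\Sigma$ \cite{ACV}, and let $\cB^\circ$ be the locus of smooth curves. Let $P\subset C$ be the preimage of the markings. It meets every connected component of $C$. The monodromy $h_i$ at a point over the $i$-th marking rotates the tangent line by $2\pi/|h_i|$. We regard equivariant forms on $C$ as forms on $\Sigma$ with values in a flat bundle, so that $\int_\Sigma=|G|^{-1}\int_C$.

Let $\cA\to\cB$ be the flat bundle whose fibre $A_P\cong\prod A^{h_i}$ consists of the equivariant maps $u:P\to A$. Write $U_P=\bigoplus U^{h_i}$ for its tangent space and $A_P^0$ for the connected group of its translations. Put
\[
V_P=H^1(C,P;U)^G,\qquad L_P=H^1(C,P;\Lambda)^G .
\]
Define $\cY\to\cA$ by its fibres
\begin{equation}\label{eq:Y}
\cY_{(C,u)}=\Big\{x\in V_P:\ \int_cx\equiv u(\partial c)\bmod\Lambda\ \text{ for all }c\in H_1(C,P;\Z)\Big\}.
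\end{equation}
A fibre is empty or a coset of $L_P$. Its points are the homotopy classes, relative to $P$, of equivariant maps $f:C\to A$ extending $u$, with $x=[df]$. (The maps with given $x$ form an affine space, so averaging gives an equivariant one.) Each $x$ has a degree $\beta(x)$.

The space $V_P$ of a nodal curve injects into that of a nearby curve. Its image consists of the classes with zero periods on the vanishing cycles. Hence $\cY$ is a Hausdorff complex orbifold, \'etale over $\cA$.

Consider the dual vector bundles
\[
\Ob=\big(H^1(C,\mathcal O(-P))\otimes U\big)^G,\qquad \E=\big(H^0(C,\omega_C(P))\otimes U^\vee\big)^G .
\]
The natural map $V_P\to\Ob$ gives a holomorphic section $s$ of $\Ob$ over $\cY$. On smooth curves we normalize it by $s_x(p)=\int_\Sigma p\wedge df$ for $p\in\E$.

\begin{lemma}\label{lem:vir}
On the degree $\beta$ part $\cY_\beta$, the zero locus of $s$ is $\Mb_{g,n}(X,\beta)$. Its localized Euler class is the virtual class.
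\end{lemma}
\begin{proof}
A rational component of $\Sigma$ with at most two special points is covered by rational curves, and any map from these to $A$ is constant. So a stable map to $X$ is a point of $\cB$ together with an equivariant holomorphic map $C\to A$. By the exponential sequence of $A$, over any base, such maps are the zeros of $s$. The obstruction theory relative to the smooth stack $\cA$ is $\Ob[-1]$. The relative intrinsic normal cone is the normal cone of the zero locus in $\cY$. Both classes are therefore the part of the expected dimension in the product of $c(\Ob)$ with the Segre class of this cone \cite[\S\S6.1, 14.1, 19.2]{Fu}.
\end{proof}

\subsection{Thom forms}
We use a version of the Mathai--Quillen form in which the metric enters linearly. Let $H$ be a Hermitian metric on $\E$. In a holomorphic frame $e_j$, let $p_j$ be the coordinates on $\E$ and $s^j$ the dual coordinates on $\Ob$. Let $\chi_j,\bar\chi_j$ be odd variables which anticommute with one-forms. Put $D'=\partial+\sum p_j\partial/\partial\chi_j$, and let $D''$ be its conjugate. Summing over repeated indices, define
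\begin{align}
S&=\pi D'D''(H_{jl}\bar\chi_l\chi_j)-\pi i\big(D'(s^j\chi_j)+D''(\bar s^j\bar\chi_j)\big)\notag\\
&=\pi\big(H_{jl}p_j\bar p_l+\bar p_l\,\partial H_{jl}\,\chi_j+p_j\,\db H_{jl}\,\bar\chi_l+\partial\db H_{jl}\,\bar\chi_l\chi_j\big)-\pi i\big(s^jp_j+ds^j\chi_j+\text{c.c.}\big),\label{eq:action}\\
\Th(H)&=\int e^{-S}\,dp\,d\chi .\notag
\end{align}
Here $dp$ is Lebesgue measure, and the Berezin integral sends each $\chi_j\bar\chi_j$ to $i/2\pi^2$.

A change of frame acts linearly on $\chi$, and on $p=D'\chi$ by the same matrix together with a nilpotent shift. The Jacobians cancel, so $\Th(H)$ is a form on the total space of $\Ob$. It is closed because $D'S=D''S=0$. It equals $e^{-\pi|s|^2}$ times a form polynomial in $s$, and its integral over a fibre is $1$.

The same normalization shows that integration over $s^j$ sets $p_j=\chi_j=0$. Hence integration along a subbundle spanned by some of the coordinates gives the form $\Th$ of the quotient bundle. This remains true with a polynomial in $\chi,\bar\chi$ inserted in the integrand.

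\section{The theta side}\label{sec:theta}

\subsection{The Hodge metric}
From now on vectors are measured with $Y$ and covectors with $Y^{-1}$; a dot denotes contraction with $Y^{-1}$. Choose coordinates $z_i$ at the markings of $\Sigma$, holomorphic in families. Let $r_ip\in(U^{h_i})^\vee$ be the coefficient of $dz_i/(2\pi i z_i)$ in $p\in\E$. On $\cB^\circ$ put
\[
H^{\rm reg}(p)=\lim_{\epsilon\to0}\Big(\frac i2\int_{|z_i|>\epsilon}pY^{-1}\wedge p^*+\frac{\log\epsilon}{2\pi}\sum_i|r_ip|^2\Big).
\]
On the bundle $\E_0=\bigcap\ker r_i$ of holomorphic forms this is the Hodge metric.

Near a point $b_0\in\cB$ we use a polydisc chart $\mathbb D$. The node $e$ of $\Sigma$ is smoothed by $z'z''=q_e$, where $q_e=\tau_e^{|h_e|}$ and $\tau_e$ is a coordinate on $\mathbb D$. Write
\[
\ell_e=\frac{\log q_e}{2\pi i}=\theta_e+iy_e .
\]
We keep $\theta_e$ in a fundamental domain and identify the spaces $V_P$ of smooth fibres by parallel transport. Let $r_ep\in(U^{h_e})^\vee$ and $w_e\in U^{h_e}$ be the periods of $p$ and $x$ around the $z'$-circle. These are $|h_e|^{-1}$ times the periods over a vanishing cycle of $C$.

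Let $\kappa_e$ be a function on the neck which rises from $0$ to $1$ as $|z'|$ decreases. Let $\kappa_i$ be a bump function equal to $1$ near the $i$-th marking. The classes $m=\sum m_i\,d\kappa_i+\sum m_e\,d\kappa_e$, with $m_i\in U^{h_i}$ and $m_e\in U^{h_e}$, form a rational subspace $V_0\subset V_P$. It is the kernel of restriction to the \emph{thick part}, the complement of the necks and of discs around the markings. For $m\in V_0$,
\[
s_m(p)=\sum r_ip(m_i)+\sum r_ep(m_e).
\]
This defines a map $r:\E\to V_0^\vee$.

\begin{lemma}\label{lem:hodge}
\textup{(a)} Let $\mathbb V$ be the local system of closed $U^\vee$-valued one-forms which are constant multiples of $d\arg z_i$ near the markings, modulo differentials of functions vanishing near the markings. There is a holomorphic map $p\mapsto[p]$ from $\E$ to $\mathbb V\otimes\mathcal O$ such that
\[
H^{\rm reg}(p)=\frac i2\int_\Sigma[p]Y^{-1}\wedge[p]^*,\qquad s_x(p)=\int_\Sigma[p]\wedge x .
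\]
\textup{(b)} On $\mathbb D\cap\cB^\circ$,
\begin{equation}\label{eq:nilp}
H^{\rm reg}=H^0+\sum_ey_e|r_e|^2,\qquad s_x(p)=s^0_x(p)-\sum_e\ell_e\,r_ep(w_e),
\end{equation}
where $H^0$ is smooth on $\mathbb D$, and $s_x^0$ is holomorphic on $\mathbb D$ and linear in $x$. On the stratum with set of nodes $I$, the form $H^0+\sum_{e\notin I}y_e|r_e|^2$ is the form $H^{\rm reg}$ of the normalization, computed with the coordinates $z',z''$.

\textup{(c)} Near $b_0$ the map $r$ is surjective, and $H^0$ is positive on $\ker r$.
\end{lemma}
\begin{proof}
(a) Near a marking,
\[
p=r_ip\,\frac{d\arg z_i}{2\pi}+dF,\qquad F=r_ip\,\frac{\log|z_i|}{2\pi i}+o(1).
\]
Subtract $d(\kappa_iF)$ to get $[p]$. The two formulas follow from Stokes' theorem. The coordinates of $[p]$ are the periods of $p$ and its regularized integrals between points of $P$, and these are holomorphic.

(b) Expand $p$ in powers of the coordinates of the two branches at a node. Its integral across the neck is then $\ell_e\,r_ep$ plus a holomorphic function. So $[p]=p^0+\sum\ell_e\,(r_ep)\,d\kappa_e$ with $p^0$ holomorphic on $\mathbb D$. Substitution in (a) gives \eqref{eq:nilp}. In the same expansion, the square norm of $p$ on the neck is $y_e|r_ep|^2$, plus the regularized square norms on the two branches, plus $o(1)$. This gives the statement on strata.

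(c) The space $V_0^\vee$ consists of the systems of residues which satisfy the residue theorem on each component of the normalization at $b_0$. All of them are realized. At $b_0$, $\ker r$ consists of the holomorphic forms on the normalization, and $H^0$ is their Hodge metric.
\end{proof}

We call a frame of $\E$ \emph{adapted} if it contains a frame of $\ker r$ and $r$ is constant on each of its members.

\subsection{The theta form}
For a metric $H$ on $\E$ put
\[
\Theta(H)=\sum_{x\in\cY}e^{2\pi i\langle\omega_t,\beta(x)\rangle}\,s_x^*\Th(H).
\]
We only use metrics which are at most the Hodge metric on $\E_0$. For these, \eqref{eq:energy} shows that the sum converges with all derivatives over $\cB^\circ$. Let $\Av$ denote the average over $A_P^0$. Let $\lambda_i$ be the operator \eqref{eq:lambda} in the $i$-th factor of $A_P$.

\begin{lemma}\label{lem:shift}
For a real function $f$ on the base, $\Av\Theta(H+f|r_i|^2)=e^{2i\partial\db f\,\lambda_i}\Av\Theta(H)$.
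\end{lemma}
\begin{proof}
Use an adapted frame on a chart in $\cB^\circ$. Averaging turns the sum over $L_P\cap V_0$ into an integral over $V_0$, which sets $rp=0$. By \eqref{eq:action}, the change of metric then multiplies $e^{-S}$ by $\exp(\pi\,\partial\db f\;r_i\chi\cdot\overline{r_i\chi})$. The differential $du_i$ enters $S$ only through $-\pi i\,du_i\,r_i\chi$, so
\begin{equation}\label{eq:chi}
\lambda_ie^{-S}=-\tfrac{\pi i}2\,(r_i\chi\cdot\overline{r_i\chi})\,e^{-S}.
\end{equation}
The lemma follows.
\end{proof}

Choose metrics on the cotangent lines at the markings and put $y_i=-\log\|dz_i\|/2\pi$. The form $2i\partial\db y_i$ represents $\psi_i$, and we denote it by the same letter. The Hermitian form
\[
H_\infty=H^{\rm reg}+\sum y_i|r_i|^2
\]
does not depend on the $z_i$. By Lemma~\ref{lem:hodge} and the compactness of $\cB$, it is positive on $\cB^\circ$ once a large constant is added to the $y_i$.

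\begin{defn}
The \emph{theta form} is $\hT_t=e^{-\sum\psi_i\lambda_i}\Av\Theta(H_\infty)$.
\end{defn}

By Lemma~\ref{lem:shift}, it equals locally $\Av\Theta(H^{\rm reg}+c\sum|r_i|^2)$ for any large constant $c$. In particular it involves no choices.

\begin{thm}\label{thm:comp}
The series \eqref{eq:Omega} converges absolutely on $\fH$. The form $\hT_t$ is integrable, it defines a closed current on $\cA$, and
\[
\hO_{g,n}(t;\alpha_1,\dots,\alpha_n)=\mathrm{st}_*\big[\hT_t\wedge\alpha_1\wedge\dots\wedge\alpha_n\big].
\]
\end{thm}

\begin{proof}
We approximate $H_\infty$ by metrics which are smooth on $\cB$ and compute the limit.

\emph{Step 1: smooth metrics.} By a partition of unity, choose near each branch of the boundary a function $\tilde y_e$ which differs from $y_e$ by a smooth function, and whose germ along the branch does not depend on the chart. On the branch, $n_e=2i\partial\db\tilde y_e$ represents $-\psi_e'-\psi_e''$. Let $\varphi$ be smooth and convex, with $\varphi(y)=0$ for $y\le-1$ and $\varphi(y)=y$ for $y\ge1$. For large $T$ put
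\[
H_T=H_\infty-\sum_e\varphi(\tilde y_e-T)\,|r_e|^2 .
\]
This replaces $y_e$ in \eqref{eq:nilp} by the smooth function $y_e^T=y_e-\varphi(\tilde y_e-T)$. So $H_T$ is a smooth metric over all of $\cB$, and $H_T\le H_\infty$. By Lemma~\ref{lem:smooth}, the series \eqref{eq:Omega} converges and
\begin{equation}\label{eq:HT}
\Omega_{g,n}(t;\alpha)=\mathrm{st}_*[\Av\Theta(H_T)\wedge\alpha]\qquad\text{for every large }T.
\end{equation}

\emph{Step 2: the limit.} Lemma~\ref{lem:poisson} gives, on $\mathbb D$ and for $T\le\infty$,
\begin{equation}\label{eq:exp}
\Av\Theta(H_T)=\int d\chi\sum_{k,x}F_{k,x}\prod_eN_e^T .
\end{equation}
The $F_{k,x}$ are smooth and independent of $T$. The factor $N_e^T$ depends on a pair of lattice vectors $(k_e,w_e)$. When this pair is not zero, $N_e^T$ converges pointwise to $N_e^\infty$ and is dominated by an integrable function of $\tau_e$. The bounds are summable. The same lemma shows that $\hT_t$ is integrable and closed.

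When $(k_e,w_e)=0$ we have $N_e^\infty=1$ and $N_e^T=e^{-\sigma\lambda_e}$, where $\lambda_e=-\frac{\pi i}2r_e\chi\cdot\overline{r_e\chi}$ and
\[
\sigma=2i\partial\db\varphi(\tilde y_e-T)=\varphi'\,n_e+2i\varphi''\,\partial\tilde y_e\wedge\db\tilde y_e .
\]
For $j\ge1$,
\[
\sigma^j=(\varphi')^jn_e^j+\big((\varphi')^j\big)'\;2i\,\partial\tilde y_e\wedge\db\tilde y_e\wedge n_e^{j-1}.
\]
The first term is bounded and tends to zero off the boundary. In the second we use the variables $(\theta_e,y_e-T)$, in which it is bounded and has fixed compact support. We have $2i\,\partial y_e\wedge\db y_e=d\theta_e\wedge dy_e$ and $\int((\varphi')^j)'=1$, and all remaining terms are $O(|\tau_e|)$. So the second term converges to $[q_e=0]\wedge n_e^{j-1}$. Dominated convergence applies in these variables for all $e$ at once. Therefore $\Av\Theta(H_T)$ converges as a current to
\begin{equation}\label{eq:limit}
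\sum_I\;[q_e=0,\ e\in I]\wedge\int d\chi\;\prod_{e\in I}\frac{e^{-n_e\lambda_e}-1}{n_e}\sum_{\substack{k,x\\ k_e=w_e=0,\ e\in I}}F_{k,x}\prod_{e\notin I}N_e^\infty ,
\end{equation}
where $I$ runs over the sets of nodes.

\emph{Step 3: the boundary terms.} Take a curve whose set of nodes is $I$. Mark the two preimages $e',e''$ of each node on its normalization, and use a tilde for the objects attached to the normalization. The locus $\{u_{e'}=u_{e''}\}$ in $\tilde\cY$ is a principal bundle over $\cY$ with group $U_I=\bigoplus_{e\in I} U^{h_e}$. This group translates $\tilde s$ along $U_I\subset\widetilde\Ob$, and $\Ob=\widetilde\Ob/U_I$. By the last property of Thom forms,
\[
\int_{\{u_{e'}=u_{e''}\}}\tilde\Theta(\tilde H)=\Theta(\tilde H|_{\E}),
\]
where the integral is over $\prod_{e\in I} A^{h_e}$. By \eqref{eq:chi}, applying $\lambda_{e'}$ on the left inserts $\lambda_e$ on the right.

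Now take $\tilde H=\tilde H^{\rm reg}+\sum y_i|r_i|^2+c\sum(|r_{e'}|^2+|r_{e''}|^2)$, average over $A_P^0$, and let $c\to\infty$. On the left, the nonconstant Fourier modes in $u_{e'},u_{e''}$ tend to zero. The integrand thus tends to $e^{\sum\psi_i\lambda_i}$ applied to the product of the theta forms of the components. The right side is given by \eqref{eq:exp} with $\tau_e=0$, $w_e=0$ and $y_e^T=2c$ for $e\in I$, by Lemma~\ref{lem:hodge}(b). Only its terms with $k_e=0$ for $e\in I$ survive. This identifies the inner sum in \eqref{eq:limit}.

The sum over $I$ of the cycles $[q_e=0,\ e\in I]$ is the pull-back to $\cB$ of $\sum_\Upsilon(\mathrm{gl}_\Upsilon)_*/|\Aut\Upsilon|$. At a node with monodromy $h$, a cover of the normalization can be glued in $|C_G(h)|/|h|$ ways, and $q_e=0$ has multiplicity $|h|$. The diagonals therefore add up to the sum of the translates of the diagonal of $A^h$ under $C_G(h)$. This is the corresponding component of $\eta^{-1}$.

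\emph{Step 4: conclusion.} Let $\Omega'$ be the family of classes $\mathrm{st}_*[\hT_t\wedge\alpha]$. By \eqref{eq:HT}, \eqref{eq:limit} and Step 3, $\Omega$ is a graph sum with $\Omega'$ at the vertices. The legs carry $e^{\psi\lambda}$ and the edges carry $(1-e^{(\psi'+\psi'')\lambda})/(\psi'+\psi'')$. Thus $e^{-z\lambda}.\Omega'=\Omega=e^{-z\lambda}.\hO$. A graph sum is the identity plus terms involving moduli spaces of smaller dimension. By induction, $\Omega'=\hO$.
\end{proof}

\subsection{Reduction to Riemann's theta function}
Fix a point $b\in\cB^\circ$, and put
\[
V=H^1(C;U)^G=V^+\oplus V^-,\qquad L=H^1(C;\Lambda)^G,\qquad U_0=H^0(C;U)^G .
\]
Here $V^+$ and $V^-$ are the parts of types $(1,0)$ and $(0,1)$. Let $A_0$ be the torus $U_0/H^0(C;\Lambda)^G$, and let $\Pi=\pi_0(A_P)$. Let $\cY_b$ be the part of $\cY$ over $b$. Each of its components is an orbit $U_P/H^0(C;\Lambda)^G$ and has an image in $L\times\Pi$. For $a\in\Pi$ and $x\in L$ set
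\begin{equation}\label{eq:nu}
\nu_a(x)=\frac{\vol A_0}{\vol A_P^0}\cdot\#\{\text{components of }\cY_b\text{ over }(x,a)\}.
\end{equation}

The real vector space $V$ carries the nondegenerate symmetric form $[\xi,x]=-\Im\int_\Sigma\xi^{T}\wedge\bar x$. Let $Z_t$ be the operator on $V\otimes_\R\C$ given by
\begin{equation}\label{eq:Z}
Z_t=(t,\ \overline{t^*},\ t^*,\ \bar t\,)\quad\text{on}\quad V^+\oplus\overline{V^+}\oplus V^-\oplus\overline{V^-}.
\end{equation}
Let $\|x\|^2=\|x^+\|^2+\|x^-\|^2$ be the harmonic energy, normalized by $\langle\omega_Y,\beta(x)\rangle=\|x^+\|^2-\|x^-\|^2$. Then
\begin{equation}\label{eq:Zx}
[Z_tx,x]=2\langle\omega_t,\beta(x)\rangle+4i\|x^-\|^2,\qquad \Im[Z_tx,x]=2\|x\|^2,\qquad \big|s_x|_{\E_0}\big|^2=4\|x^-\|^2 .
\end{equation}
So $Z_t$ is a point of the Siegel upper half space of $V$. For a periodic function $\nu$ on a lattice in $V$ and a complex linear form $\zeta$ on $V\otimes_\R\C$, define
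\[
\vartheta_\nu(\zeta,Z)=e^{\frac\pi2(\Im Z)^{-1}(\zeta,\zeta)}\sum_x\nu(x)\,e^{\pi i[Zx,x]+2\pi i\zeta(x)},
\]
where $(\Im Z)^{-1}$ is the bilinear form dual to $\Im[Zx,x]$.

Let $e_j$ be an adapted frame near $b$. The Gauss--Manin derivative of $[e_j]$ has no residues, so it has a class in $H^1(C;U^\vee)^G$. Add holomorphic combinations of the frame of $\E_0$ to the $e_j$ so that, at $b$, these classes $\nabla e_j$ have type $(0,1)$. The map $e_j\mapsto\nabla e_j$ is then the Kodaira--Spencer map. It is independent of $t$ and commutes with $\End(U)^G$. Put
\[
\nabla\chi=\sum\nabla e_j\,\chi_j,\qquad \zeta_\chi(x)=\frac12\Big(\int_\Sigma\nabla\chi\wedge x+\text{c.c.}\Big).
\]

\begin{prop}\label{prop:theta}
At $b$, on the component $a$ of $A_P$, we have $\hT_t=\Phi_t[\nu_a]$, where
\[
\Phi_t[\nu]=\frac{c}{\det(H^{\rm reg}|_{\E_0})}\int d\chi\;e^{\pi i(du\,r\chi+\mathrm{c.c.})}\;\vartheta_\nu(\zeta_\chi,Z_t).
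\]
The constant $c$ depends on the frame, but not on $t$ or $\Lambda$.
\end{prop}
\begin{proof}
Averaging gives the sum over $x\in L$, with weights $\nu_a(x)$, of integrals over $U_P/U_0$. Such an integral restricts $p$ to $\E_0$. By Lemma~\ref{lem:hodge}(a) and the choice of frame, $\partial H_{jl}=0$ at $b$ whenever $e_l\in\E_0$. So the terms of \eqref{eq:action} containing $\partial H$ or $\db H$ vanish. The same lemma gives
\[
ds^j\chi_j=du\,r\chi+\int_\Sigma\nabla\chi\wedge x,\qquad \partial\db H_{jl}\,\bar\chi_l\chi_j=\frac i2\int_\Sigma\nabla\chi\,Y^{-1}\wedge(\nabla\chi)^*=-\frac12(\Im Z_t)^{-1}(\zeta_\chi,\zeta_\chi).
\]
The remaining integral over $\E_0$ is $e^{-4\pi\|x^-\|^2}/\det(H^{\rm reg}|_{\E_0})$. Now use \eqref{eq:Zx}.
\end{proof}

An element $\gamma\in\prod U(m_\rho,m_\rho)$ acts on $V\oplus V$ and preserves the symplectic form $[\xi,x']-[\xi',x]$. By \eqref{eq:std} and \eqref{eq:Z},
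\begin{equation}\label{eq:CZD}
Z_{\gamma t}=\gamma Z_t,\qquad \gamma_{21}Z_t+\gamma_{22}=(J,\ \overline{J'},\ J',\ \bar J\,).
\end{equation}
Write $\langle\Phi,\alpha\rangle$ for the coefficient of the volume form of $U_P$ in $\Phi\wedge\alpha$. Write $\Delta=\det_{V^-}/\det_{U_0}$.

\begin{lemma}\label{lem:transfer}
Suppose that $\vartheta_{\nu'}(\zeta,Z_{\gamma t})=f\cdot\vartheta_\nu\big(\zeta\circ(\gamma_{21}Z_t+\gamma_{22}),Z_t\big)$ for all $\zeta$ and some $f\in\C$. Then
\[
\langle\Phi_{\gamma t}[\nu'],\alpha\rangle=f\;|\det\nolimits_{V^-}J|^{-2}\,\Delta(J)\,\overline{\Delta(J')}\;\langle\Phi_t[\nu],J^\sharp\alpha\rangle .
\]
\end{lemma}
\begin{proof}
The form $\zeta_\chi$ vanishes on $V^-\oplus\overline{V^-}$. Composing it with \eqref{eq:CZD} therefore replaces $(\chi,\bar\chi)$ by $(\chi J,\overline{\chi J'})$. Take these as new variables. This produces the factor $\det_{\Ob}J\;\overline{\det_{\Ob}J'}$ and applies $(J^\sharp)^{-1}$ to $du,d\bar u$. Moving the substitution to $\alpha$ divides by $\det_{U_P}J\;\overline{\det_{U_P}J'}$. The exact sequence $0\to U_0\to U_P\to\Ob\to V^-\to0$ shows that $\det_{\Ob}/\det_{U_P}=\Delta$. Finally $\E_0$ is dual to $V^-$, so by \eqref{eq:std} the determinant of its metric is multiplied by $|\det_{V^-}J|^2$.
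\end{proof}

We shall also need the topological Euler characteristic and the Riemann--Roch formula for the flat bundle $U$ on $\Sigma$. For invertible $J\in\End(U)^G$ they read
\begin{equation}\label{eq:euler}
\frac{\det_VJ}{(\det_{U_0}J)^2}=(\det J)^{2g-2}\prod_i\det\nolimits_{U/U^{h_i}}J,\qquad \dim V^--\dim U_0=(g-1)\dim A+\sum_i\age h_i .
\end{equation}

\section{Warming up: $E$ and $[E/\Z_2]$}\label{sec:warm}
This section checks signs and constants, and is not used in the proofs. Let $E$ be an elliptic curve of volume $1$. Put
\[
G_2(t)=-\frac1{24}+\sum_{m\ge1}\sigma_1(m)e^{2\pi imt},\qquad \widehat G_2(t)=G_2(t)+\frac1{8\pi Y}.
\]
The function $\widehat G_2$ is modular of weight $2$. For $X=E$ we have $\int\Omega_{1,1}(\mathrm{pt})=G_2$ and $\lambda(\mathrm{pt})=1/4\pi Y$. The loop graph in \eqref{eq:completion} adds $1/8\pi Y$, so $\int\hO_{1,1}(\mathrm{pt})=\widehat G_2$. Equation \eqref{eq:hae} becomes the anomaly equation of \cite{OPi}.

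For $X=[E/\Z_2]$, let $a,b,c,d$ be the four twisted classes in any order. Put $q=e^{\pi it}$ and $f(q)=G_2(t/2)$. By \cite{ST}, the four-point functions in genus zero are
\[
\langle a,a,a,a\rangle=6f(q^4),\qquad\langle a,a,b,b\rangle=\tfrac23\big(f_{\rm even}(q)-f(q^4)\big),\qquad\langle a,b,c,d\rangle=f_{\rm odd}(q).
\]
Formula \eqref{eq:completion} adds $1/8\pi Y$ for each way of splitting the insertions into two pairs of equal classes. Thus the first function completes to $6\widehat G_2(2t)$. The sum over all $4^4$ quadruples completes to $24\widehat G_2(t/2)$. The map $\mathsf S_t$ sends the class at the origin to $\frac t2(a+b+c+d)$. Theorem~\ref{thm:T} therefore asserts
\[
6\,\widehat G_2(-2/t)=t^{-2}\,(t/2)^4\cdot24\,\widehat G_2(t/2),
\]
which is the transformation law of $\widehat G_2$.

\section{The main case: arbitrary $[A/G]$}\label{sec:main}
By Theorem~\ref{thm:comp}, it suffices to prove the corresponding identities of differential forms at each point $b\in\cB^\circ$.

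\subsection{Modularity}
We use the classical transformation law of theta functions \cite[Ch.~II \S5, Ch.~V \S1]{Ig}, in the following form. Let $\nu$ be a function on $L/NL$, and let $\gamma\in Sp(L^\vee\oplus L)$ be congruent to $1$ modulo $8N^2$. Then
\begin{equation}\label{eq:igusa}
\vartheta_\nu(\zeta,\gamma Z)=\varepsilon\,\det(\gamma_{21}Z+\gamma_{22})^{1/2}\;\vartheta_\nu\big(\zeta\circ(\gamma_{21}Z+\gamma_{22}),Z\big),\qquad\varepsilon^8=1 .
\end{equation}
The usual exponential factor is absorbed by the prefactor in our definition of $\vartheta_\nu$.

\begin{proof}[Proof of Theorem~\ref{thm:mod}]
We first bound the level uniformly. Lifting an element of $L$ to $H^1(C,P;\Lambda)$ and summing over $G$ shows that the image of $L_P$ in $L$ contains $|G|L$. Since $L_P$ acts on the fibres \eqref{eq:Y}, each $\nu_a$ is a function on $L/|G|L$.

Let $\hat L=H^1(C;\hat\Lambda)^G$. By Poincar\'e duality on $C$, the dual $L^\vee$ of $L$ for $[\,,]$ is the image of $H^1(C;\hat\Lambda)$ under $\sum_{h\in G}h$. Hence $|G|\hat L\subset L^\vee\subset\hat L$. Let $\Gamma'\subset\Gamma_X$ be the principal congruence subgroup of level $8|G|^3$. Its elements preserve $L^\vee\oplus L$ and are congruent to $1$ modulo $8|G|^2$ on it. So \eqref{eq:igusa} applies to $\gamma\in\Gamma'$ and $\nu=\nu_a$.

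All the determinants that occur are monomials in the determinants of the isotypic blocks. Since $\gamma\in\prod SU(m_\rho,m_\rho)$, \eqref{eq:std} shows that each takes conjugate values on $J$ and $J'$. By \eqref{eq:CZD}, the hypothesis of Lemma~\ref{lem:transfer} holds with $\nu'=\nu=\nu_a$ and
\[
f=\varepsilon(\gamma)\,\det\nolimits_{V^+}J\;\overline{\det\nolimits_{V^-}J},\qquad\varepsilon(\gamma)^8=1 .
\]
We may assume $\nu_a\ne0$. Then $\varepsilon(\gamma)$ is independent of $t$ by continuity. It is a character of $\Gamma'$ because $J$ is a cocycle.

This character may depend on $b$ and $a$. However, $\Gamma_X$ is the group of integral points of its Zariski closure, so it is finitely generated \cite{BHC}, and so is $\Gamma'$. The common kernel $\Gamma$ of all characters of $\Gamma'$ of order dividing $8$ therefore has finite index.

For $\gamma\in\Gamma$, the scalar in Lemma~\ref{lem:transfer} is $\det_VJ/(\det_{U_0}J)^2$. By \eqref{eq:euler} and \eqref{eq:J}, this is the required formula.
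\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:Z}]
In both cases the nontrivial elements of $G$ have isolated fixed points. So $\mathsf J$ acts on every twisted class by $\det J$, and the weight is $2g-2+n$. For $\Z_3$ acting by scalars on $(\C/\Z[e^{2\pi i/3}])^3$, the domain $\fH$ is the Hermitian upper half space of degree $3$, and $\Gamma_X$ is an arithmetic subgroup of $SU(3,3)$ over $\Q(\sqrt{-3})$. For $\Z_7$ we have $\Lambda=\Z[e^{2\pi i/7}]$ and weights $(1,2,4)$, so $\fH$ is a product of three upper half planes. Here $\Gamma_X$ is arithmetic in the special unitary group of a hyperbolic plane over $\Q(e^{2\pi i/7})$, which is $SL_2$ over $\Q(\cos\frac{2\pi}7)$.
\end{proof}

\subsection{T-duality}
Now let $G$ fix the origin. The orbifolds $X$ and $\hat X$ have the same $U$, $V$ and $\E$, and differ only in their lattices. Hats denote the objects attached to $\hat X$.

The space $\cY_b$ is now a group. Let $\cL$ be the image and $K$ the kernel of $\pi_0\cY_b\to V\times\Pi$. Then $\cL$ is discrete and cocompact. By \eqref{eq:nu}, $\nu_a(x)$ vanishes off $\cL$, and on $\cL$ it takes the value
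\[
c_X=|K|\,\vol A_0/\vol A_P^0 .
\]
Give $V$ the measure which is self-dual for $[\,,]$, and give $\Pi$ counting measure. Pair $V\times\hat\Pi$ with $V\times\Pi$ by $e^{2\pi i[\xi,x]}e(\hat a,a)$, where $e(\hat a,a)=\prod e_{h_i}(\hat a_i,a_i)$.

\begin{lemma}\label{lem:dual}
The group $\hat\cL$ is the annihilator of $\cL$, and
\[
\mu:=\frac{c_{\hat X}}{c_X\covol\hat\cL}=(\vol A)^{2g-2+n}\Big(\frac{\vol A_P^0}{|\Pi|\,\vol\hat A_P^0}\Big)^{1/2}.
\]
\end{lemma}
\begin{proof}
Let $\Sigma^\circ$ be the complement of small discs around the markings, and regard $\Lambda$ and $A$ as local systems on it. Put $\cJ=H^1(\Sigma^\circ,\partial\Sigma^\circ;A)$. This equals $H^1(C,P;A)^G$, because $H^0(C,P;A)=0$. Let $\delta:A_P=H^0(\partial\Sigma^\circ;A)\to\cJ$ be the connecting map. By \eqref{eq:Y}, $\cY_b$ is the kernel of
\[
\Xi:V_P\times A_P\to\cJ,\qquad \Xi(x,u)=\exp x-\delta u .
\]
By Poincar\'e--Lefschetz duality, $\hat\cJ$ is the character group of $H^1(\Sigma^\circ;\Lambda)$. The latter is the group of homotopy classes of sections of $A$ over $\Sigma^\circ$. A class comes from a point $(x,u)\in\cY_b$ exactly when its restriction to $\partial\Sigma^\circ$ is torsion. That restriction is then $(1-h_i)u_i\in\Lambda/(1-h_i)\Lambda$. On such a class, the character $\hat\Xi(\xi,\hat u)$ takes the value $e^{2\pi i[\xi,x]}e(\hat u,u)$.

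It follows that $(\xi,\hat u)$ annihilates $\cL$ if and only if $\hat\Xi(\xi,\hat u)$ factors through $H^1(\partial\Sigma^\circ;\Lambda)/\text{torsion}$. This means that it lies in $\delta(\hat A_P^0)$, that is, that the image of $(\xi,\hat u)$ in $V\times\hat\Pi$ lies in $\hat\cL$. This proves the first claim.

We turn to volumes. Give $V_P$ the measure induced by those of $U_P/U_0$ and $V$. We use three facts.
\begin{enumerate}
\item We have $K=\pi_0(A_P^0\cap\ker\delta)$, so $\vol\delta(A_P^0)=1/c_X$. Since $(V\times\Pi)/\cL=\operatorname{im}\Xi/\delta(A_P^0)$, we get $\covol\cL=c_X\vol(\operatorname{im}\Xi)$.
\item The cokernel of $\Xi$ is dual to the group of torsion classes in $H^1(\Sigma^\circ;\hat\Lambda)$ which vanish on the boundary. This group is $\hat K$. So $\vol(\operatorname{im}\Xi)=\vol\cJ/|\hat K|$.
\item A cell decomposition of $(\Sigma^\circ,\partial\Sigma^\circ)$ with one $2$-cell gives an exact sequence
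\[
0\to\cJ\to A^{2g-1+n}\to A\to H^2(\Sigma^\circ,\partial\Sigma^\circ;A)\to0 .
\]
The last term is the torus dual to $\hat A_0$. So $\vol\cJ=c\,(\vol A)^{2g-2+n}/\vol\hat A_0$. Here $c$ is the Jacobian of the corresponding sequence of vector spaces, and does not depend on $\Lambda$.
\end{enumerate}
Apply these facts to both $X$ and $\hat X$. With the same $c$ in the two cases, we obtain
\[
\mu':=\frac{c_X}{c_{\hat X}\covol\cL}=\frac{\vol\hat A_P^0}{c\,(\vol A)^{2g-2+n}},\qquad \mu=\frac{\vol A_P^0\,(\vol A)^{2g-2+n}}{c}.
\]
The first claim gives $\covol\cL\cdot\covol\hat\cL=|\Pi|$, so $\mu\mu'=1/|\Pi|$. The formula follows from $\mu^2=(\mu\mu')(\mu/\mu')$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:T}]
Take $\gamma=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$, so that $(J,J')=(t,t^*)$ and $Z_{\gamma t}=-Z_t^{-1}$. The Fourier transform of the Gaussian $e^{-\pi i[Z_t^{-1}\xi,\xi]}$ is
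\[
\det\nolimits_{V^+}(t/i)\;\overline{\det\nolimits_{V^-}(t/i)}\;e^{\pi i[Z_tx,x]} .
\]
Indeed, the square of the prefactor is the usual determinant by \eqref{eq:Z}, and the prefactor is positive when $B=0$. Apply Poisson summation on $V\times\hat\Pi$ and Lemma~\ref{lem:dual}. The hypothesis of Lemma~\ref{lem:transfer} then holds with
\[
\nu'=\hat\nu_{\hat a},\qquad \nu=\sum_ae(\hat a,a)\,\nu_a,\qquad f=\mu\,\det\nolimits_{V^+}(t/i)\;\overline{\det\nolimits_{V^-}(t/i)} .
\]
We have $\overline{\Delta(t^*)}=\Delta(t)$. By \eqref{eq:euler}, the scalar in Lemma~\ref{lem:transfer} is therefore
\[
\mu\,(-1)^{\dim V^--\dim U_0}\,\frac{\det_V(t/i)}{\det_{U_0}(t/i)^2}=\mu\,(\det t)^{2g-2}\prod_ie^{\pi i\age h_i}\det\nolimits_{U/U^{h_i}}(t/i).
\]
Integration over a component of $\hat A_P$ multiplies $\langle\Phi,\alpha\rangle$ by $\vol\hat A_P^0$, and integration over a component of $A_P$ multiplies it by $\vol A_P^0$. Finally,
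\[
\mu\,\frac{\vol\hat A_P^0}{\vol A_P^0}=(\vol A)^{2g-2}\prod_i\vol A\,\Big(\frac{\vol\hat A^{h_i}}{|\pi_0A^{h_i}|\,\vol A^{h_i}}\Big)^{1/2}.
\]
These are the factors in \eqref{eq:S}.
\end{proof}

\appendix
\section{Estimates near the boundary}
We work on a small polydisc $\mathbb D$ around $b_0$, with $u$ in a compact chart. Put $M=L_P\cap V_0$. Write $\underline x$ for the image of $x$ in $V_P/V_0$; it determines the $w_e$. We choose representatives $x$ of the cosets of $M$ which depend affinely on $\underline x$. The letters $c,c'$ denote positive constants.

\begin{lemma}\label{lem:smooth}
Let $H$ be a smooth metric on $\E$ over $\cB$ which is at most the Hodge metric on $\E_0$. Then $\Theta(H)$ is integrable. For every closed form $\varpi$ on $\cA$,
\[
\int_{\cA}\Theta(H)\wedge\varpi=\sum_\beta e^{2\pi i\langle\omega_t,\beta\rangle}\int_{[\Mb_{g,n}(X,\beta)]^{\rm vir}}\varpi ,
\]
and the sum converges absolutely.
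\end{lemma}
\begin{proof}
Put $\mathcal E(x)=2\pi\langle\omega_Y,\beta(x)\rangle+\pi|s_x|^2$. By \eqref{eq:Zx} we have $|s_x|^2\ge4\|x^-\|^2$. Hence
\begin{equation}\label{eq:energy}
\mathcal E(x)\ge2\pi\|x\|^2\qquad\text{and}\qquad\mathcal E(x)\ge\tfrac\pi2|s_x|^2 .
\end{equation}
The harmonic representative of $x$ has energy at least $c|\underline x|^2$ on the thick part. By Cauchy--Schwarz it has energy at least $c\,y_e|w_e|^2$ on the neck $e$. Thus
\begin{equation}\label{eq:lower}
\mathcal E(x)\ge c\Big(|\underline x|^2+\sum y_e|w_e|^2+|s_x|^2\Big).
\end{equation}
In an adapted frame, $M$ translates $s_x$ by a constant lattice and does not change $ds_x$. By \eqref{eq:nilp}, $ds_x$ is $O(1+|\underline x|)$ in terms of smooth forms and of the $d\tau_e/\tau_e$ with $w_e\ne0$. For those $e$, \eqref{eq:lower} supplies a factor $|\tau_e|^c$, since $w_e$ lies in a lattice. Consequently
\begin{equation}\label{eq:L1}
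\int_{\cY}\big|e^{2\pi i\langle\omega_t,\beta\rangle}\,s^*\Psi\big|<\infty
\end{equation}
for every form $\Psi$ on $\Ob$ which is bounded by a polynomial times $e^{-\pi|s|^2}$.

Next, $|s|$ is proper on $\cY_\beta$. Indeed, if $|s_x|$ is bounded and $\beta$ is fixed, then \eqref{eq:lower} bounds $\underline x$, and it bounds $y_e$ whenever $w_e\ne0$. By \eqref{eq:nilp} only finitely many $x$ remain. The sheet of each of them extends over the divisors with $w_e=0$.

Integrating radially from infinity and cutting off near the zero section, write $\Th(H)=\Th_0+d\Psi$. Here $\Th_0$ is a compactly supported Thom form and $\Psi$ is as in \eqref{eq:L1}. By properness and Lemma~\ref{lem:vir}, $s^*\Th_0$ represents the virtual class on $\cY_\beta$. The term $d(s^*\Psi)$ contributes zero, by Stokes' theorem with cut-off functions of $|s|$ and by \eqref{eq:L1}. Absolute convergence also follows from \eqref{eq:L1}.
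\end{proof}

\begin{lemma}\label{lem:poisson}
For large $T\le\infty$ there is an expansion \eqref{eq:exp}. In it, $x$ runs over the cosets of $M$, and $k$ runs over the elements of $V_0^\vee$ with $\Re k(M)\subset\Z$ and with $k_i=0$ at all markings. Put $v_e=k_e+iw_e^*B$. After shrinking $\mathbb D$, the following hold uniformly in $T$.
\begin{enumerate}
\item The form $F_{k,x}$ is smooth on $\mathbb D$ and independent of $T$, and
\[
|F_{k,x}|\lesssim\exp\Big(-c(|k|^2+|\underline x|^2)+c'\sum(|v_e|^2+|w_e|^2)\Big).
\]
\item If $(k_e,w_e)=0$, then $N_e^T=\exp(2i\partial\db y_e^T\,\lambda_e)$.
\item Otherwise $|N_e^T|\lesssim(1+|\tau_e|^{c-2})\,e^{-c'(|v_e|^2+|w_e|^2)}$, and $N_e^T\to N_e^\infty$ pointwise where $\tau_e\neq0$.
\end{enumerate}
Moreover $\hT_t$ is integrable, and closed as a current.
\end{lemma}
\begin{proof}
Use an adapted frame. Replacing $x$ by $x+m$, with $m\in M$, multiplies $e^{2\pi i\langle\omega_t,\beta\rangle}e^{-S}$ by
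\[
\exp2\pi i\Big(\Re\,rp(m)+\frac i2\sum_e(m_e^*tw_e-w_e^*tm_e)\Big).
\]
The integrand is a polynomial times a Gaussian in $p$. Poisson summation over $M$ therefore replaces the integral over $rp$ by a sum over $k$, in which $rp$ and $\overline{rp}$ take independent complex values. At a marking these are $k_i$ and $\bar k_i$, and averaging selects $k_i=0$. At a node they are
\[
\rho=v_e-w_e^*Y,\qquad\tilde\rho=\overline{v_e+w_e^*Y}.
\]
Let $N_e^T$ collect the terms of $e^{-S}$ which contain $y_e^T$ or $\ell_e$, where $y_e^\infty=y_e$. Dropping the index $e$ and writing $\chi$ for $r_e\chi$, we find from \eqref{eq:action} and \eqref{eq:nilp}
\begin{multline*}
\log N^T=-\pi\big(y^T\rho\cdot\tilde\rho+\partial y^T\,\chi\cdot\tilde\rho+\db y^T\,\rho\cdot\bar\chi-\partial\db y^T\,\chi\cdot\bar\chi\big)\\
-\pi i\big(\ell\,\rho(w)+d\ell\,\chi(w)+\bar\ell\,\tilde\rho(\bar w)+d\bar\ell\,\bar\chi(\bar w)\big).
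\end{multline*}
Let $F_{k,x}$ be the rest, integrated over $\ker r$. This gives \eqref{eq:exp} and (2).

The form $F_{k,x}$ is a polynomial in $(k,\underline x)$ times the exponential of a quadratic polynomial, with coefficients smooth on $\mathbb D$. Let $Q_b$ be the real part of the quadratic term at $b$. On the subspace $k=w=0$, the class $\underline x$ is a class on the normalization at $b_0$. By \eqref{eq:Zx} on that curve, $Q_{b_0}=-2\pi\|\underline x\|^2$ there, which is negative definite. This subspace is the kernel of $(k,\underline x)\mapsto(v,w)$. So $Q_b-c'\sum(|v_e|^2+|w_e|^2)$ is negative definite for large $c'$ and for $b$ near $b_0$. This proves (1).

The real part of the scalar term of $\log N^T$ is
\[
-\pi y^T(|v|^2-|w|^2)-2\pi y|w|^2\ \le\ -\pi y^T|v|^2-\pi y|w|^2,
\]
because $y^T\le y$. Shrink $\mathbb D$ so that $y^T\ge c'$ for all large $T$. Half of this exponent absorbs the polynomial factors and gives $e^{-c'(|v|^2+|w|^2)}$.

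For the other half, note that $(v,w)$ is a nonzero vector of a lattice. Where $\tilde y\le T+1$, the difference $y-y^T$ is bounded, so we gain a factor $|\tau|^c$. In that region the derivatives of $y^T$ and $\ell$ are bounded in terms of $d\tau/\tau$, $d\bar\tau/\bar\tau$ and smooth forms. Where $\tilde y\ge T+1$, the derivatives of $y^T$ are bounded smooth forms. There $d\ell$ occurs only if $w\ne0$, and then we again gain $|\tau|^c$. This proves (3), and with (1) it gives integrability.

For $T=\infty$, every term containing $d\tau_e/\tau_e$ or its conjugate carries a factor $|\tau_e|^c$. The boundary terms in Stokes' theorem on $\{|\tau_e|\ge\epsilon\}$ therefore tend to zero with $\epsilon$. So $\Av\Theta(H_\infty)$ is a closed current. The same holds for $\hT_t$, since $\lambda_i$ commutes with $d$ on invariant forms.
\end{proof}

\end{document}
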